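# Optimal Transport from Log-Concave Distributions in Subexponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study algorithmic optimal transport in $\mathbb R^n$ under the squared Euclidean cost: given one sample $x\sim\mu$, find its destination $y\sim\nu$. Beigi, Etesami, Mahmoody and Najafi gave an efficient algorithm whose cost approaches that of the best *online* transport from a product distribution. For the true optimum, at inverse polynomial accuracy and without smoothness assumptions, the known algorithms take time exponential in $n$. Our main result is an algorithm that runs in time $2^{\tilde O(\sqrt n)}$ whenever $\mu$ is log-concave and $\nu$ has a polynomially bounded, but otherwise arbitrary, density with respect to a log-concave distribution. Its output is within any prescribed inverse polynomial distance of the Brenier map, in mean square. We also prove the following.

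- The algorithm optimally transports the standard Gaussian to its conditioning on any set of inverse polynomial measure, using only membership queries. It also optimally transports one convex body to another.
- For a log-concave source and an arbitrary target, both compactly supported, the entropic potential at inverse temperature $\beta$ is within $3\sqrt n/\beta$ of the Brenier potential in $L^2$. The algorithm rests on a high-moment form of this estimate.

## 1 Introduction

The optimal transport (OT) problem asks for a coupling of $\mu$ and $\nu$ that minimizes $\mathbb E|x-y|^2$. We write $\mathsf T(\mu,\nu)$ for the minimum. When $\mu$ has a density, the optimal coupling is $y=\nabla\varphi(x)$ for a convex function $\varphi$ [Bre91]. The map $\nabla\varphi$ is the *Brenier map*.

**Computational and Statistical OT.** The general way to compute this map is to replace both distributions by grids or samples and solve a matching problem. This takes exponentially many points in the dimension. Smoothness improves the rates [HR21, VMR+21, JP26], but those results treat the dimension as a constant. Computing $\mathsf T$ in time polynomial in the number of bits of accuracy is #P-hard even for a uniform cube and a two-point target [TSK23]. That hardness says nothing about inverse polynomial accuracy.

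**Algorithmic Transport.** Beigi, Etesami, Mahmoody and Najafi [BEMN25], building on computational concentration of measure [EMM20], asked for a different kind of algorithm. It receives a single $x\sim\mu$, has oracle access to the distributions, and must find a destination $y\sim\nu$ of small or optimal cost. For product sources they approach the cost of the Knothe–Rosenblatt transport, which they show to be the best online transport. In particular, they transport the Gaussian $\gamma^n$ to $\gamma^n|S$ at cost $O(\log(1/\gamma^n(S)))$.

That bound is optimal for the worst set $S$, but it can be far from optimal for the given one. For $S=\{x:x_2\sin(kx_1)>0\}$, the online cost is a positive constant, while the optimal cost tends to $0$ as $k\to\infty$. This leaves the following question.

> *Can the optimal transport itself be evaluated, to inverse polynomial accuracy, without paying exponentially in the dimension?*

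### 1.1 Our Contributions

We answer this question positively for log-concave sources.

**Main Result: Optimal Transport in Subexponential Time.** Let $\mu$ be log-concave. Let $\nu$ be obtained from a log-concave distribution by reweighting with any function $f$ that has values in $[0,1]$ and mean at least $\varepsilon$. Theorem 7 evaluates the Brenier map and estimates the optimal cost, to accuracy $\delta$, in time
$$\exp\big(O(\sqrt n\,\log^5B)\big).$$
Here $B$ bounds $n$, $1/\varepsilon$, $1/\delta$ and the scale parameters of the two log-concave distributions. The algorithm uses polynomial space. The function $f$ is a black box, so the target may be disconnected and the Brenier map discontinuous.

**Gaussians and Convex Bodies.** Corollary 9 applies the theorem to $\gamma^n$ and $\gamma^n|S$, which is the membership-oracle setting of [BEMN25], and to uniform distributions on two convex bodies. We know of no earlier $2^{o(n)}$-time algorithm with inverse polynomial accuracy in either case.

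**Entropic Potentials Without Regularity.** Adding entropy to the transport problem gives a potential that converges to $\varphi$ as the temperature $1/\beta$ vanishes [NW22]. We bound the speed of this path, with no assumption on the target beyond compact support (Theorem 4). Corollary 5 gives the rate $3\sqrt n/\beta$. The earlier rates of this order that we know require a regular Brenier map or a discrete target, and their constants depend on that structure (see, e.g., [Del22]).

**The Approach.** A potential on $\mathbb R^n$ is too large to store. However, if each step of an iteration reads the previous potential at polynomially many points, then the $d$-th iterate can be evaluated recursively in time $\mathrm{poly}^d$, as in local graph algorithms [PR07]. What matters is therefore the *number of steps*. The known bounds for Sinkhorn's iteration are polynomial in $\beta$ [CDV24], and we need $\beta\ge n/\delta$, so they do not beat a grid. For general matching problems, local algorithms must in fact pay exponentially in the inverse accuracy [BRR23].

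We follow the entropic path instead, multiplying $\beta$ by $1+1/\tilde O(\sqrt n)$ in each round. The difficulty is to show that a round changes the rescaled potential by only a small constant, outside a set of inverse polynomial measure. We prove an $L^2$ bound from Prékopa's theorem, and upgrade it to a tail bound using a sequence of obstacle problems. Each round then takes logarithmically many linear projections, which we compute by random walks. The error of a round is absorbed into the target distribution, so errors add up across rounds and are never amplified.

**Related Ideas.** Following the entropic path by a differential equation goes back to [CS94]. Prékopa's theorem was used to prove strong concavity of the transport dual in [DM23, Del22, CDV24]. Lemma 2 is a form of the dimensional Brascamp–Lieb inequality [Ngu14, BGG18] and of concentration of information [BM11, FMW16]. Our obstacle problem is the divisible sandpile [LP09], and a related decomposition gives dimension-free weak-type bounds for Riesz transforms [OSS26]. The cooling rate $1/\sqrt n$ is familiar from simulated annealing [KV06]. Theorem 4, and the algorithm built on it, are new to our knowledge.

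**What Remains Open.** Our running time is not polynomial, and we do not know whether the exponent $\sqrt n$ is necessary. Also, our output has distribution $\nu$ only up to an inverse polynomial total variation error, whereas the online transport of [BEMN25] is exact.

## 2 Basic Concepts

**Notation.** We write $|\cdot|$ for the Euclidean norm and $\mathsf{TV}$ for total variation distance. Logarithms are natural, and $C$ and $O(\cdot)$ denote absolute constants. Norms $\|\cdot\|_p$ and inner products of functions are taken under the coupling being discussed. For a function $F(x,y)$ we put
$$P_XF=\mathbb E[F\mid x],\qquad P_YF=\mathbb E[F\mid y].$$
On functions of $y$, the operator $Q=P_YP_X$ is a self-adjoint Markov operator.

**Computational Model.** As in [BEMN25], algorithms work with real numbers. Arithmetic operations, elementary functions, uniform random numbers and oracle calls have unit cost.

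**Entropic Couplings.** In Sections 2 and 3, $\mu$ has density proportional to $e^{-V}$ on a convex body $K$, where $V$ is convex and bounded. The target $\nu$ is any distribution. Both are supported in the ball of radius $R$ about the origin.

For $\beta>0$, the *entropic coupling* $\pi_\beta$ is the unique coupling of $\mu,\nu$ of the form
$$\pi_\beta(dx,dy)=e^{\beta x\cdot y-\Theta(x)-\Psi(y)}\,dx\,\nu(dy)$$
with $\Theta,\Psi$ bounded. These functions are unique up to additive constants and depend differentiably on $\beta$ (Theorem 11). The constraint on the first marginal says that, up to a constant,
$$\Theta=V+\Phi,\qquad \Phi(x)=\log\int e^{\beta x\cdot y-\Psi(y)}\,\nu(dy).$$
In particular $\Theta$ is convex. The function $\Phi/\beta$ is the *entropic potential*. We put
$$U(x,y)=\Theta(x)+\Psi(y)-\beta x\cdot y,\qquad \bar U=U-P_YU .$$
Given $y$, the point $x$ has the log-concave density $e^{-U(\cdot,y)}$. The kernel of $Q$ with respect to $\nu$ is bounded above and below by positive constants, which may depend on $\beta$ and $R$. So if $g\in L^2(\nu)$ and $(I-Q)g$ is bounded, then $g$ is bounded.

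## 3 Basic Tools

### 3.1 Properties of Entropic Couplings

**Lemma 1 (Spectral Gap).** *Let $\Gamma\ge1+\beta^2R^4$. Under $\pi_\beta$, all $g\in L^2(\nu)$ and $h\in L^2(\mu)$ satisfy*
$$\operatorname{Var}g\le\Gamma\,\mathbb E\operatorname{Var}(g\mid x)=\Gamma\langle g,(I-Q)g\rangle,\qquad \operatorname{Var}h\le\Gamma\,\mathbb E\operatorname{Var}(h\mid y).$$

*Proof.* Let $a=P_Xg$. Then $\nabla a=\beta\operatorname{Cov}(y,g\mid x)$, so $|\nabla a|^2\le\beta^2R^2\operatorname{Var}(g\mid x)$. The Poincaré inequality (Theorem 10) gives $\operatorname{Var}a\le\beta^2R^4\,\mathbb E\operatorname{Var}(g\mid x)$. Since $\operatorname{Var}g=\operatorname{Var}a+\mathbb E\operatorname{Var}(g\mid x)$, the first claim follows.

Equivalently, $P_X$ has squared norm at most $1-1/\Gamma$ on centered functions of $y$. Its adjoint $P_Y$ has the same norm on centered functions of $x$, which is the second claim. ∎

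The next lemma is the source of the factor $\sqrt n$.

**Lemma 2 (Consequences of Log-Concavity).** *Under $\pi_\beta$ the following hold for every $y$.*

1. *We have $P_Y\bar U^2\le n$ and $P_YU-\inf_xU(x,y)\le n$. For $|u|\le1/2$, we have $P_Ye^{u\bar U}\le e^{nu^2}$.*
2. *For a bounded function $g$ of $y$, let $a=P_Xg$ and $D_g=P_Y[\operatorname{Var}(g\mid x)]-\operatorname{Var}(a\mid y)$. Then*
$$\big(P_Y[\bar Ua]\big)^2\le nD_g,\qquad\text{and moreover}\qquad \mathbb E D_g=\|(I-Q)g\|_2^2 .$$

*Proof.* Fix $y$ and define
$$U_\sigma(x)=U(x,y)+\log\mathbb E[e^{\sigma g}\mid x].$$
Up to an affine function of $x$, this is $V(x)+\log\int e^{\beta x\cdot y'+\sigma g(y')-\Psi(y')}\nu(dy')$. It is therefore jointly convex in $(x,\sigma)$. Its perspective $\kappa U_{\sigma/\kappa}(x/\kappa)$ is jointly convex on $\{(x,\sigma,\kappa):\kappa>0,\ x\in\kappa K\}$. By Prékopa's theorem, the function
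$$F(\sigma,\kappa)=\log\int_{\kappa K}e^{-\kappa U_{\sigma/\kappa}(x/\kappa)}dx=n\log\kappa+\log\int_Ke^{-\kappa U_{\sigma/\kappa}(x)}dx$$
is concave. Near $\sigma=0$,
$$\kappa U_{\sigma/\kappa}=\kappa U+\sigma a+\frac{\sigma^2}{2\kappa}\operatorname{Var}(g\mid x)+O_g(\sigma^3).$$
So at $(0,1)$ we have $F=0$, $F_\kappa=n-P_YU$, and
$$F_{\sigma\sigma}=-D_g,\qquad F_{\sigma\kappa}=P_Y[\bar Ua],\qquad F_{\kappa\kappa}=P_Y\bar U^2-n .$$
The Hessian is negative semidefinite. This gives $P_Y\bar U^2\le n$ and the inequality in Part 2.

Concavity also gives $F(0,\kappa)\le(\kappa-1)(n-P_YU)$. Dividing by $\kappa$ and letting $\kappa\to\infty$ yields $-\inf_xU\le n-P_YU$. Taking $\kappa=1-u$ yields $\log P_Ye^{u\bar U}\le n(-u-\log(1-u))\le nu^2$.

Finally,
$$\mathbb ED_g=\langle g,(I-Q)g\rangle-\langle g,(Q-Q^2)g\rangle=\|(I-Q)g\|_2^2.\qquad∎$$

We will repeatedly use the following consequence of Part 1:
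$$\mathbb E\,e^{|\bar U|/(2\sqrt n)}\le3.\tag{1}$$

**Lemma 3 (Cost of the Entropic Coupling).** *We have $\mathbb E_{\pi_\beta}|x-y|^2\le\mathsf T(\mu,\nu)+2n/\beta$.*

*Proof.* Let $\phi=\Theta/\beta$ and $\phi^*(y)=\sup_{x\in K}(x\cdot y-\phi(x))$. Then
$$\phi(x)+\phi^*(y)-x\cdot y=\big(U-\inf\nolimits_xU\big)/\beta.$$
This has mean at most $n/\beta$ under $\pi_\beta$, by Lemma 2. Under any coupling, $\mathbb E\,x\cdot y\le\mathbb E_\mu\phi+\mathbb E_\nu\phi^*$. Expanding the square finishes the proof. ∎

### 3.2 The Speed of the Entropic Path

Normalize $\Theta_\beta$ to have mean zero under $\mu$, and define
$$A_\beta=\beta\,\partial_\beta\Theta_\beta-\Theta_\beta,\qquad\text{so that}\qquad\partial_\beta(\Theta_\beta/\beta)=A_\beta/\beta^2 .\tag{2}$$

**Theorem 4 (Speed of the Entropic Path).** *Let $\Gamma\ge1+\beta^2R^4$. For every target $\nu$,*
$$\|A_\beta\|_2\le2\sqrt n,\qquad\text{and}\qquad\|A_\beta\|_p\le C\sqrt n\,p^2\quad\text{for all }p\ge\log(4n\Gamma).$$

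*Proof.* Write $A=A_\beta$ and $w=P_YA$. Both are bounded and have mean zero.

**The Linearized Equation.** The derivative $\beta\partial_\beta(-U)$ equals $-U-A$ plus a function of $y$. Both marginals of $\pi_\beta$ are fixed, so this derivative has conditional mean zero given $y$, and also given $x$. The first condition shows that it equals $-\bar U-A+w$. The second then gives
$$A=P_Xw-P_X\bar U.\tag{3}$$
Applying $P_Y$ gives $(I-Q)w=-P_YP_X\bar U$. Hence, for bounded $g$ and $a=P_Xg$,
$$\langle w,(I-Q)g\rangle=-\mathbb E[\bar Ua].\tag{4}$$

**The Second Moment.** By Lemma 1 we can solve $(I-Q)g=w$. Equation (4) and Lemma 2 give
$$\|w\|_2^2\le\mathbb E\sqrt{nD_g}\le\sqrt n\,\|w\|_2.$$
So $\|w\|_2\le\sqrt n$, and (3) gives $\|A\|_2\le2\sqrt n$.

**Spreading a Small Mass.** Let $\ell\ge\log(4n\Gamma)$ and $m=e^{-\ell}$. We claim that every function $q_0$ of $y$ with $0\le q_0\le1$ and $\mathbb Eq_0=m$ satisfies
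$$|\langle w,q_0\rangle|\le C\sqrt n\,\ell^2m.\tag{5}$$
To prove this, we spread $q_0$ out in stages, halving its height each time.

Suppose that $0\le q\le2\lambda$ and $\mathbb Eq=m$, where $2m\le\lambda\le1/2$. Minimize
$$\tfrac12\langle g,(I-Q)g\rangle+\langle\lambda-q,g\rangle\qquad\text{over }g\in L^2(\nu),\ g\ge0 .$$
This convex functional is at least $\operatorname{Var}g/(2\Gamma)+m\,\mathbb Eg-\sqrt{\operatorname{Var}g}$. It is thus coercive, and a minimizer $g$ exists. Put
$$q'=q-(I-Q)g,\qquad E=\{g>0\}.$$
The optimality conditions say that $q'\le\lambda$, with equality on $E$. Outside $E$ we have $q'=q+Qg\ge0$. Therefore $0\le q'\le\lambda$, $\mathbb Eq'=m$, and $g$ is bounded. Moreover,
$$\nu(E)\le\frac m\lambda\le\frac12,\qquad\|(I-Q)g\|_2^2\le4\lambda m,\qquad\mathbb E[1_{E^c}\,Qg]\le m.\tag{6}$$
The middle bound holds because $|q-q'|\le2\lambda$ and $\|q-q'\|_1\le2m$. Since $g$ vanishes on at least half of the space, Lemma 1 also gives
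$$\|g\|_2\le\sqrt{2\operatorname{Var}g}\le\sqrt2\,\Gamma\,\|(I-Q)g\|_2\le2\Gamma .$$

**The Cost of One Stage.** By (4), $\langle w,q-q'\rangle=-\mathbb E[\bar Ua]$, where $a=P_Xg\ge0$. We split this expectation according to whether $y\in E$.

On $E$, Lemma 2, Cauchy–Schwarz and (6) give
$$\big|\mathbb E[1_E\,\bar Ua]\big|\le\mathbb E\big[1_E\sqrt{nD_g}\big]\le\sqrt{n\,\nu(E)}\;\|(I-Q)g\|_2\le2\sqrt n\,m .$$

Outside $E$ we use $a\ge0$ and $P_Ya=Qg$. For any threshold $\theta$,
$$\big|\mathbb E[1_{E^c}\,\bar Ua]\big|\le\theta\,\mathbb E[1_{E^c}\,Qg]+\|\bar U1_{|\bar U|>\theta}\|_2\,\|a\|_2\le\theta m+C\Gamma\sqrt n\,e^{-\theta/(8\sqrt n)},$$
where the last step uses (1) and Hölder's inequality. Take $\theta=16\sqrt n\,\ell$. As $\Gamma e^{-\ell}\le1$, the right side is $O(\sqrt n\,\ell m)$. Thus
$$|\langle w,q-q'\rangle|\le C\sqrt n\,\ell m.$$

**Summing the Stages.** Apply this construction with $\lambda=1/2,1/4,\dots$ as long as $\lambda\ge2m$. After $O(\ell)$ stages we reach a function $q$ with $0\le q\le4m$. It satisfies $|\langle w,q\rangle|\le4m\|w\|_1\le4m\sqrt n$. Summing over the stages proves (5).

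If the set $\{w>C\sqrt n\,\ell^2\}$ had measure more than $m$, a multiple of its indicator would violate (5). The same holds for $-w$. Hence
$$\nu\big(|w|>C\sqrt n\,\ell^2\big)\le2e^{-\ell}\qquad\text{for all }\ell\ge\log(4n\Gamma).$$
Integrating this tail gives $\|w\|_p=O(\sqrt n\,p^2)$ for $p\ge\log(4n\Gamma)$. By (1), $\|\bar U\|_p=O(\sqrt n\,p)$. The theorem now follows from (3). ∎

**Corollary 5 (Convergence of Entropic Potentials).** *Let $\varphi$ be the Brenier potential from $\mu$ to $\nu$. For every $\beta>0$,*
$$\inf_{c\in\mathbb R}\|\Phi_\beta/\beta-\varphi-c\|_{L^2(\mu)}\le3\sqrt n/\beta .$$

*Proof.* The functions $\Phi_\beta/\beta$ are convex and $R$-Lipschitz, and $V/\beta\to0$ uniformly. By the proof of Lemma 3, every uniform limit point of $\Theta_\beta/\beta$ as $\beta\to\infty$ is an optimal dual potential. Such a potential is unique on $K$ up to a constant. So $\Theta_\beta/\beta$ converges to the centered version of $\varphi$.

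Integrating (2) from $\beta$ to $\infty$ bounds the $L^2$ distance to this limit by $2\sqrt n/\beta$. Finally, $\operatorname{Var}_\mu V\le n$, by the computation of $F_{\kappa\kappa}$ in Lemma 2 applied to $\mu$ itself. ∎

For comparison, when $\mu$ and $\nu$ are both standard Gaussian, an explicit calculation gives the error $(1+o(1))\sqrt{n/8}/\beta$ as $\beta\to\infty$.

### 3.3 From Cost to Map

The following standard convexity argument turns a bound on the cost into a bound on the map.

**Lemma 6 (Nearly Optimal Couplings).** *Let $\mu,\nu$ have finite second moments and let $\mu$ have a density. Suppose their Brenier potential $\varphi$ is finite on $\mathbb R^n$. If a coupling has cost at most $\mathsf T(\mu,\nu)+2\xi$, then for every $s>0$,*
$$\mathbb E|y-\nabla\varphi(x)|\le\frac{n\xi}s+\sum_{i=1}^n\mathbb E\big[\partial_i\varphi(x+se_i)-\partial_i\varphi(x-se_i)\big].$$
*If $\varphi$ is $R$-Lipschitz, the $i$th summand is at most $2R$ times the total variation distance between $\mu$ and its translate by $2se_i$.*

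*Proof.* Let $\Delta=\varphi(x)+\varphi^*(y)-x\cdot y\ge0$, where $\varphi^*$ is the convex conjugate. By duality, $\mathbb E\Delta\le\xi$. The definition of $\varphi^*$ gives $\varphi(x\pm se_i)-\varphi(x)\ge\pm sy_i-\Delta$. By convexity, both $y_i$ and $\partial_i\varphi(x)$ lie in
$$\big[\partial_i\varphi(x-se_i)-\Delta/s,\ \ \partial_i\varphi(x+se_i)+\Delta/s\big],$$
and $\partial_i\varphi(x)$ is at least $\Delta/s$ away from both endpoints. Sum over $i$ and take expectations. The last claim follows from $|\partial_i\varphi|\le R$. ∎

## 4 Algorithmic Optimal Transport for Log-Concave Sources

**Theorem 7 (Main Result).** *Let $K=[-r,r]^n$ with $r\ge1$, and put $R=r\sqrt n$. Let $V,W:K\to\mathbb R$ be convex and $L$-Lipschitz, and let $f:K\to[0,1]$ be measurable with $\int fe^{-W}\ge\varepsilon\int e^{-W}$. Let*
$$\mu\propto e^{-V},\qquad\nu\propto fe^{-W},\qquad B=\max\{2,n,R,L,1/\varepsilon,1/\delta\}.$$
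*There is a randomized algorithm, with evaluation oracles for $V,W,f$, that runs in time $\exp(O(\sqrt n\log^5B))$ and space $B^{O(1)}$. On input $x\sim\mu$, its output $y$ satisfies the following.*

1. *The distribution of $y$ is within total variation distance $\delta$ of $\nu$.*
2. *$\mathbb E|x-y|^2\le\mathsf T(\mu,\nu)+\delta$.*
3. *$\mathbb E|y-\nabla\varphi(x)|^2\le\delta$, where $\nabla\varphi$ is the Brenier map.*

*Within the same time bound, one can estimate $\mathsf T(\mu,\nu)$ to within $\delta$ with probability $2/3$, and one can transport $\nu$ back to $\mu$ with guarantees 1 and 2.*

*Proof.* Below, "polynomial" means $B^{O(1)}$.

**Parameters.** For large absolute constants $c_1,c_2,c_3$, set
$$\delta_1=B^{-c_1},\qquad\beta_0=\delta_1/R^2,\qquad\beta_*=n/\delta_1,\qquad\Gamma=1+4\beta_*^2R^4,$$
$$p=\lceil c_2\log B\rceil,\qquad\eta=e^{-p},\qquad t=\frac1{c_3\sqrt n\,p^2}.$$
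The constant $c_2$ is chosen last. We replace $f$ by $(f+\varepsilon\delta_1)/2$. This changes $\nu$ by at most $\delta_1$ in total variation, which we account for at the end. From now on $|\log f|=O(\log B)$.

**States.** A *state* is a pair $(\beta,\hat\Psi)$. Here $\hat\Psi:K\to\mathbb R$ is a deterministic function, given by a subroutine, that is uniformly within $1$ of a convex $\beta R$-Lipschitz function. The state defines a coupling $\pi$ by drawing $x\sim\mu$ and then
$$y\ \propto\ e^{\beta x\cdot y-\hat\Psi(y)}\,\nu(dy).\tag{7}$$
Let $\hat\nu$ be the distribution of $y$. The *error* of the state is $\mathsf{TV}(\hat\nu,\nu)$.

The coupling $\pi$ is *exactly* the entropic coupling of $\mu$ and $\hat\nu$ at $\beta$, with
$$\Theta(x)=V(x)+\log\int e^{\beta x\cdot y-\hat\Psi(y)}\,\nu(dy)+\text{const}.$$
So all of Section 3 applies to it. We choose the constant so that $\Theta(0)=0$.

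**The Transportation Algorithm.** Start from the state $(\beta_0,0)$, whose error is at most $2\delta_1$. While $\beta<\beta_*$, perform the round below. Then, on input $x$, output a sample from (7).

Let $\Pi$ be the orthogonal projection of $L^2(\pi)$ onto the *additive* functions $h(x)+g(y)$. Define
$$\mathcal N(\xi)=e^{[\xi]}-1-[\xi],$$
where $[\xi]$ is $\xi$ clipped to $[-1/3,1/3]$. This function is bounded by $1$ and is $\frac12$-Lipschitz. A round has three steps.

1. Compute a function $\hat\Theta$ with $\sup|\hat\Theta-\Theta|\le\eta$. Put $G(x,y)=t(\beta x\cdot y-\hat\Theta(x))$.
2. Let $z_0=0$. For $i=0,\dots,3p-1$, compute $z_{i+1}=h_{i+1}(x)+g_{i+1}(y)$ such that
$$\big\|z_{i+1}-\Pi\big(G+\mathcal N(G-z_i)\big)\big\|_2=O(\eta),\qquad|\mathbb Eh_{i+1}|=O(\eta).$$
3. Let $h$ be $h_{3p}$ clipped to $[-1,1]$, and let $\beta'=(1+t)\beta$. Compute $\hat\Psi'$ uniformly within $\eta$ of
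$$\Psi'(y)=\log\int_Ke^{\beta'x\cdot y-(1+t)\hat\Theta(x)-h(x)}\,dx.$$

The function $\Psi'$ is convex and $\beta'R$-Lipschitz, whatever $h$ is. So $(\beta',\hat\Psi')$ is again a state. The number of rounds is $M=O(\sqrt n\log^3B)$. The following lemma is proved in Section 4.1.

**Lemma 8 (One Round).** *A round increases the error by at most $O(\Gamma\eta^{1/6})$.*

**Implementing a Round.** To "compute" a function, we draw a random seed of polynomial length once and keep it. The function is then evaluated on demand, deterministically, by calling earlier functions.

The exponents in (7) and in Step 3 are within $O(\log B)$ of concave functions with polynomial Lipschitz constants. Theorem 12 therefore lets us sample from these densities and integrate them, to any inverse polynomial accuracy, with polynomially many calls.

The two log-integrals in Steps 1 and 3 are Lipschitz functions of their argument. We round that argument to a grid with $\exp(B^{O(1)})$ points and take a union bound over the grid. One seed then gives the required uniform accuracy with probability $1-\eta$.

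Given $\hat\Theta$, Theorem 12 also samples $x$ given $y$, from the density proportional to $e^{\beta x\cdot y-\hat\Theta(x)}$. By making $\hat\Theta$ more accurate, we can thus sample both conditionals of $\pi$ to any inverse polynomial accuracy.

For Step 2, let $F=G+\mathcal N(G-z_i)$. It is bounded by a polynomial $b$ that does not depend on $z_i$. The normal equations for $\Pi F=h_F+g_F$, with $\mathbb Eh_F=0$, are solved by
$$h_F=\sum_{j\ge0}(P_XP_Y)^jP_X(F-P_YF),\qquad g_F=P_Y(F-h_F).\tag{8}$$
By Lemma 1, cutting the series after $J=\lceil\Gamma\log(b\Gamma/\eta)\rceil$ terms changes it by $O(\eta)$ in $L^2$. The truncated sum at $x$ is the expectation of
$$\sum_{j<J}\big(F(x_j,y_j)-F(x_{j+1},y_j)\big),$$
where $x_0=x$, $y_j$ is drawn given $x_j$, and $x_{j+1}$ is drawn given $y_j$.

Let $h_{i+1}(x)$ be the average over polynomially many such walks. Let $g_{i+1}(y)$ be the average of $F(x,y)-h_{i+1}(x)$ over polynomially many samples of $x$ given $y$. The quantities averaged are $O(Jb)$, so samplers with error $\eta/(J^2b)$ cause a bias of $O(\eta)$. With enough samples, the variance at each input is at most $\eta^3$. By Fubini's theorem and Markov's inequality, the seeds meet the requirements of Step 2 with probability $1-O(\eta)$.

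**Running Time.** Each function defined in a round makes polynomially many calls to earlier ones, and a round adds $O(p)$ levels of calls. The recursion has depth $O(Mp)=O(\sqrt n\log^4B)$. The time is therefore $B^{O(Mp)}=\exp(O(\sqrt n\log^5B))$. The seeds and the recursion stack take polynomial space. These bounds hold even if a seed fails.

**Transportation and Cost.** For large $c_2$, all seeds succeed with probability $1-\delta_1$, and Lemma 8 bounds the final error by
$$2\delta_1+O(M\Gamma\eta^{1/6})=O(\delta_1).$$
So the output is $O(\delta_1)$-close to the original $\nu$ in total variation. Changing a marginal by $\alpha$ in total variation changes $\mathsf T$ by at most $4R^2\alpha$. Lemma 3, applied to $\mu$ and $\hat\nu$, therefore gives
$$\big|\mathbb E|x-y|^2-\mathsf T(\mu,\nu)\big|=O(R^2\delta_1).$$
For large $c_1$ this proves Parts 1 and 2. Averaging $|x-y|^2$ over polynomially many runs, with $x$ sampled by Theorem 12, estimates $\mathsf T(\mu,\nu)$.

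**The Brenier Map.** Modify $y$ on an event of probability $O(\delta_1)$ so that its distribution is exactly $\nu$. Lemma 6 then applies with $\xi=O(R^2\delta_1)$, and we may take $\varphi$ to be $R$-Lipschitz on $\mathbb R^n$.

On every axis-parallel line, the conditional density of $\mu$ is unimodal and at most $L+1$. So translating $\mu$ by $2se_i$ changes it by at most $2s(L+1)$ in total variation. Taking $s=\sqrt{\delta_1}$ gives
$$\mathbb E|y-\nabla\varphi(x)|=O\big(nR(R+L)\sqrt{\delta_1}\big).$$
This distance never exceeds $2R$, so Part 3 follows for large $c_1$.

**Inverse Transport.** On input $y\sim\nu$, sample $x$ given $y$ under the final coupling. Since $\mathsf{TV}(\nu,\hat\nu)=O(\delta_1)$, the same bounds hold. ∎

### 4.1 Analysis of One Round

*Proof of Lemma 8.* Let $\pi$ be the coupling of the current state. Let $\pi'$ be the entropic coupling at $\beta'$ of the *same* marginals $\mu,\hat\nu$. We compare the round with $\pi'$, and use $\nu$ only in the last step. This is what prevents old errors from being amplified. All norms below are under $\pi$.

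**The Exact Correction Is Small.** Apply Theorem 4 along the entropic path of $(\mu,\hat\nu)$. By (2),
$$h^\circ:=\Theta_{\beta'}-(1+t)\Theta_\beta=\beta'\int_\beta^{\beta'}A_u\,\frac{du}{u^2},\qquad\text{so}\qquad\|h^\circ\|_p\le Ct\sqrt n\,p^2\le\frac1{20e}$$
for large $c_3$. Hence the set $\mathcal B=\{x:|h^\circ(x)|>1/20\}$ has $\mu(\mathcal B)\le\eta$.

Let $\bar h$ be $h^\circ$ clipped to $[-1/20,1/20]$, and define
$$\rho=\frac{e^{-t\bar U-\bar h}}{P_Y\,e^{-t\bar U-\bar h}} .$$
If $\bar h$ were replaced by $h^\circ$, then $\rho$ would be the density of $\pi'$ with respect to $\pi$.

By Jensen's inequality and Lemma 2, the logarithm of the denominator lies in $[-1/20,\,1/20+nt^2]$. So $|\log\rho|\le t|\bar U|+1/6$. Now (1) gives
$$\mathbb E\,e^{4|\log\rho|}=O(1),\qquad\Pr\big[|\log\rho|>1/3\big]\le3e^{-1/(12t\sqrt n)}\le\eta.\tag{9}$$

The measures $\rho\pi$ and $\pi'$ have the same second marginal $\hat\nu$. Given $y$, they are proportional outside $\mathcal B$. Their distance is therefore at most the sum of the masses they give to $\mathcal B$:
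$$\mathsf{TV}(\rho\pi,\pi')\le\|\rho\|_2\sqrt\eta+\eta=O(\sqrt\eta).\tag{10}$$
The first marginal of $\pi'$ is $\mu$, so $\|P_X(\rho-1)\|_1=O(\sqrt\eta)$. Interpolating with the $L^4$ bound in (9) gives
$$\|P_X(\rho-1)\|_2=O(\eta^{1/6}).$$
Since $P_Y(\rho-1)=0$, formula (8) and Lemma 1 yield
$$\|\Pi(\rho-1)\|_2^2=\langle P_X(\rho-1),\,h_{\rho-1}\rangle\le\Gamma\,\|P_X(\rho-1)\|_2^2=O(\Gamma\eta^{1/3}).\tag{11}$$

**Step 2 Finds the Correction.** The map
$$\mathcal S(z)=\Pi\big(G+\mathcal N(G-z)\big)$$
is a $\frac12$-contraction of $L^2(\pi)$. Let $\xi=\log\rho$ and $z^\circ=G-\xi$. By the definitions of $G$ and $\bar U$,
$$z^\circ=\bar h(x)+t\big(\Theta(x)-\hat\Theta(x)\big)+(\text{a function of }y).$$
Thus $z^\circ$ is additive, and
$$\mathcal S(z^\circ)-z^\circ=\Pi\big(\xi+\mathcal N(\xi)\big).$$
Where $|\xi|\le1/3$, we have $\xi+\mathcal N(\xi)=\rho-1$. Elsewhere the two sides differ by $O(e^{|\xi|})$. By (9), this difference has $L^2$ norm $O(\eta^{1/4})$. Together with (11), we get
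$$\|\mathcal S(z^\circ)-z^\circ\|_2=O(\sqrt\Gamma\,\eta^{1/6}).$$
The guarantee of Step 2 and the contraction property now give
$$\|z_{i+1}-z^\circ\|_2\le\tfrac12\|z_i-z^\circ\|_2+O(\sqrt\Gamma\,\eta^{1/6}).$$
Since $\|z^\circ\|_2\le b+O(1)$, after $3p$ iterations the distance is $O(\sqrt\Gamma\,\eta^{1/6})$.

For any additive function, Lemma 1 gives
$$\|k(x)+g(y)\|_2^2\ge\mathbb E\operatorname{Var}(k\mid y)\ge\operatorname{Var}(k)/\Gamma .$$
Hence, with $c=\mathbb E(h_{3p}-\bar h)$,
$$\|h_{3p}-\bar h-c\|_2=O(\Gamma\eta^{1/6}).$$
Here $|c|\le1/20+O(\eta)$, so $\bar h+c$ takes values in $[-1,1]$. The same bound therefore holds for the clipped function $h$.

**The New State.** Consider the conditional density
$$k(x\mid y)=e^{\beta'x\cdot y-(1+t)\hat\Theta(x)-h(x)-\Psi'(y)}.$$
It is obtained from the conditional density of $\rho\pi$ by multiplying by $e^{d(x)}$ and normalizing, where
$$d=\bar h+c-h+(1+t)(\Theta-\hat\Theta),\qquad|d|\le2,\qquad\|d\|_2=O(\Gamma\eta^{1/6}).$$
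Reweighting a distribution by $e^d$ with $|d|\le2$ changes it by $O(\mathbb E|d|)$ in total variation. Averaged over $y\sim\hat\nu$, the change is $O(\|\rho\|_2\|d\|_2)$. By (10), drawing $y\sim\hat\nu$ and then $x\sim k(\cdot\mid y)$ gives an $x$ whose distribution is $O(\Gamma\eta^{1/6})$-close to $\mu$.

Now draw $y\sim\nu$ instead, and let $\mu'$ be the resulting distribution of $x$. Then
$$\mathsf{TV}(\mu',\mu)\le\mathsf{TV}(\nu,\hat\nu)+O(\Gamma\eta^{1/6}).$$
In this experiment, $y$ given $x$ is proportional to $e^{\beta'x\cdot y-\Psi'(y)}\nu(dy)$. So this Markov kernel sends $\mu'$ exactly to $\nu$, and it sends $\mu$ to within $\mathsf{TV}(\mu',\mu)$ of $\nu$. Replacing $\Psi'$ by $\hat\Psi'$ changes the kernel by $O(\eta)$ in total variation and turns it into the kernel (7) of the new state. ∎

## 5 Algorithmic Optimal Transport for Gaussians and Convex Bodies

**Corollary 9 (Gaussian Sets and Convex Bodies).** *Guarantees 1–3 of Theorem 7, and the estimate of $\mathsf T(\mu,\nu)$, can be achieved in the following settings.*

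1. *$\mu=\gamma^n$ and $\nu=\gamma^n|S$, where $\gamma^n(S)\ge\varepsilon$ and $S$ is given by a membership oracle. The time is $\exp\big(O(\sqrt n\log^5\frac{2n}{\varepsilon\delta})\big)$.*
2. *$\mu$ and $\nu$ are uniform on convex bodies $K_1,K_2$, given by their gauge functions. Both bodies contain the unit ball and lie in the ball of radius $r$. The time is $\exp\big(O(\sqrt n\log^5\frac{2nr}\delta)\big)$.*

*Proof.* In both cases we apply Theorem 7, with a much smaller accuracy parameter $\delta'$, to distributions that are $O(\delta')$-close to $\mu,\nu$ in total variation. By Cauchy–Schwarz, altering a coupling on an event of probability $O(\delta')$ changes its cost by $O(\sqrt{\delta'm_4})$, where $m_4$ bounds the fourth moments involved. This transfers guarantees 1 and 2 and the estimate of $\mathsf T$. Guarantee 3 then follows from Lemma 6, once its summands are bounded. We pass from the first moment to the second by interpolating with the fourth.

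For Part 1, let $\delta'=(\varepsilon\delta/2n)^C$ and $r=2\sqrt{\log(n/\delta')}$. Use $V=W=|x|^2/2$ and $f=1_S$ on $[-r,r]^n$, and return $0$ on inputs outside this cube. The cube misses at most $2\delta'^2$ of the Gaussian measure, and $m_4=O(n^2/\varepsilon)$. For $s\le1$, the $i$th summand in Lemma 6 equals
$$2e^{-s^2/2}\,\mathbb E\big[\partial_i\varphi(x)\sinh(sx_i)\big]=O(s)\,\|\partial_i\varphi\|_2=O(s/\sqrt\varepsilon).$$

For Part 2, let $\delta'=(\delta/2nr)^C$ and $L=2n/\delta'$. On $[-r,r]^n$, use
$$V=L\,(\|x\|_{K_1}-1)_+,\qquad W=L\,(\|y\|_{K_2}-1)_+,\qquad f=1.$$
These potentials are convex and $L$-Lipschitz. The mass outside each body, relative to its volume, is at most
$$\int_0^\infty Le^{-Lu}\big((1+u)^n-1\big)\,du\le\frac n{L-n}\le\delta'.$$
For a vector $v$ with $|v|\le1$, the set $(1-|v|)K_1+v$ lies in both $K_1$ and $K_1+v$. So translating $\mu$ by $v$ changes it by at most $n|v|$ in total variation, and each summand in Lemma 6 is $O(rns)$. ∎

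## Appendix: Borrowed Results

**Theorem 10 (Log-Concave Measures [Pré73, FNT12]).** *If $H(x,u)$ is jointly convex, with values in $(-\infty,\infty]$, then $u\mapsto\log\int e^{-H(x,u)}dx$ is concave. If $\mu$ is log-concave on a convex body of diameter $d$, then $\operatorname{Var}_\mu a\le(d/\pi)^2\,\mathbb E_\mu|\nabla a|^2$ for all smooth $a$.*

**Theorem 11 (Existence and Differentiability; see [CL20]).** *In the setting of Section 2, bounded functions $\Theta,\Psi$ exist and are unique up to replacing them by $\Theta+c,\Psi-c$. After normalization, they are continuously differentiable in $\beta$ in the supremum norm.*

Existence and uniqueness are classical. Differentiability in $\beta$ follows as in [CL20], by applying the implicit function theorem to
$$(\beta,\Psi)\mapsto\int e^{\beta x\cdot y-\Psi(y)-\Phi(x)}\,\mu(dx)-1,$$
with $\Phi$ defined from $(\beta,\Psi)$ as in Section 2. This smooth map sends $L^\infty(\nu)$ modulo constants to the centered functions in $L^\infty(\nu)$. At a solution its derivative in $\Psi$ is $-(I-Q)$, which is invertible because the kernel of $Q$ is bounded below.

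**Theorem 12 (Nearly Log-Concave Sampling and Integration [AK91, FKP94]).** *Let $F_0$ be convex and $\Lambda$-Lipschitz on $K=[-r,r]^n$, where $r,\Lambda\ge1$. Let $F$ be measurable with $|F-F_0|\le\alpha$. Given an evaluation oracle for $F$, one can*

1. *sample from the density proportional to $e^{-F}$, with total variation error $\eta$; and*
2. *estimate $\log\int_Ke^{-F}$ to within $\eta$, with failure probability $\zeta$.*

*Both take worst-case time $\mathrm{poly}(n,r,\Lambda,e^\alpha,1/\eta,\log(1/\zeta))$.*

We use the cited papers only for the following fact. On a grid of inverse polynomial mesh, whose cells have diameter at most $1/\Lambda$, the lazy Metropolis walk with weights $e^{-F_0}$ has spectral gap $1/\mathrm{poly}(n,r,\Lambda)$. Changing the weights to $e^{-F}$ loses at most a factor $e^{O(\alpha)}$ in the gap.

To sample, run this walk to a cell with center $v$, pick a uniform point $x$ in the cell, and accept it with probability $e^{F(v)-F(x)-2\alpha-1}$. To integrate, write the integral as a product of ratios of $\int e^{-uF}$, for polynomially many equally spaced $u\in[0,1]$. Estimate each ratio by sampling, and take the median of independent repetitions.
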